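\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{\bf Theorem}
\newtheorem{lem}[thm]{\bf Lemma}
\newcommand{\claim}[1]{\vskip 5pt\noindent{\bf Claim #1:}}
\newcommand{\sm}{\setminus}

\title{The extremal function for complete minors\\ in large highly connected graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sufficiently large $(p-2)$-connected graph $G$ with more than
$$(p-2)|V(G)|-\binom{p-1}{2}$$
edges has a $K_p$ minor. This bound is exact, and it confirms a conjecture of Seymour and Thomas which was previously known for $p\le 9$.

The proof has two independent parts. We establish the bound for $(p-2)$-connected graphs with a large $K_{p-3,n}$ minor, and we show that every large counterexample would have such a minor.
\end{abstract}

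\section{Introduction}

The number of edges needed to force a small complete minor is given by a theorem of Mader. (Graphs are finite and simple, and $v(G)$ and $e(G)$ are the numbers of vertices and edges of $G$.)

\begin{thm}[Mader~\cite{Mader}]\label{thm:mader}
Let $p\le7$. If $v(G)\ge p-1$ and $e(G)>(p-2)v(G)-\binom{p-1}2$, then $G$ has a $K_p$ minor.
\end{thm}

In the next two cases one more edge is needed.

\begin{thm}[J{\o}rgensen~\cite{Jor}, Song and Thomas~\cite{ST}]\label{thm:89}
If $v(G)\ge8$ and $e(G)\ge6v(G)-19$, then $G$ has a $K_8$ minor. If $v(G)\ge9$ and $e(G)\ge7v(G)-26$, then $G$ has a $K_9$ minor.
\end{thm}

Cs\'oka, Lo, Norin, Wu and Yepremyan~\cite{CLNWY} used these results to find the extremal function for disjoint unions of copies of $K_p$ when $p\le9$. For large $p$ Mader's formula fails badly: Kostochka~\cite{Kos} and Thomason~\cite{Tho} showed that the number of edges per vertex needed to force $K_p$ has order $p\sqrt{\log p}$. The known dense examples, however, are assembled from pieces of bounded size along small cuts. Seymour and Thomas (see~\cite{ST}) conjectured that Mader's formula holds for every $p$ if the graph is large and $(p-2)$-connected. For $p\le9$ this follows from Theorem~\ref{thm:mader} and the description of the extremal graphs in~\cite{Jor,ST}. Our main result proves the conjecture.

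\begin{thm}\label{thm:main}
For every $p$ there exists $N$ such that every $(p-2)$-connected graph $G$ with $v(G)\ge N$ and
$$e(G)>(p-2)v(G)-\binom{p-1}{2}$$
has a $K_p$ minor.
\end{thm}

The join of $K_{p-2}$ with an independent set shows that the bound is tight.

B\"ohme, Kawarabayashi, Maharry and Mohar~\cite{BKMM} proved that connectivity linear in $p$ forces a $K_p$ minor in large graphs. Norin and Thomas announced (see~\cite{FKMPW}) that every large $p$-connected graph with no $K_p$ minor can be made planar by deleting $p-5$ vertices. This would give the bound of Theorem~\ref{thm:main} for $p$-connected graphs. The cases $p=6$ and $p=7$ of their statement are proved in~\cite{KNTW} and~\cite{seven}. We do not use these results.

By Theorem~\ref{thm:mader} we may assume that $k:=p-2\ge3$, and we fix $k$ from now on. Theorem~\ref{thm:main} is then the combination of the next two theorems.

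\begin{thm}\label{thm:B}
There exists $n$ such that every $k$-connected graph $G$ with a $K_{k-1,n}$ minor and $e(G)>kv(G)-\binom{k+1}2$ has a $K_{k+2}$ minor.
\end{thm}

\begin{thm}\label{thm:A}
For all $n$ and $C$, every sufficiently large $k$-connected graph $G$ with $e(G)\ge kv(G)-C$ has a $K_{k+2}$ minor or a $K_{k-1,n}$ minor.
\end{thm}

Theorem~\ref{thm:B} is proved in Section~\ref{sec:B}, using a theorem of Wollan on rooted minors. For Theorem~\ref{thm:A} we arrange many dense pieces of $G$ along disjoint paths and study how the paths can be permuted. This framework comes from~\cite{BKMM,FKMPW,KNTW}, and the cyclic structures we obtain resemble the wheels of Geelen and Joeris~\cite{GJ}. The main new step is an edge count. Roughly, if $t$ interchangeable paths have $\ell$ neighbouring paths, then they carry at most $2t+\ell$ edges per vertex, while they can be used to build a complete minor of order $2t+\ell+2$. Section~\ref{sec:A} reduces Theorem~\ref{thm:A} to this count and to a rooted minor theorem needed when $2t+\ell=k$. These are proved in Sections~\ref{sec:count} and~\ref{sec:pocket}.

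\medskip
For vertex sets $X,Y$ we write $e(X)$ for the number of edges inside $X$, $e(X,Y)$ for the number between $X$ and $Y$, and $N(X)$ for the set of neighbours of $X$ outside $X$. A \emph{model} of a minor is its family of branch sets. A model or minor is \emph{rooted} at $X$ if the vertices of $X$ lie in distinct branch sets. A \emph{separation} $(A,B)$ has $A\cup B=V(G)$ and no edge between $A\sm B$ and $B\sm A$. Its \emph{separator} is $A\cap B$, its \emph{order} is $|A\cap B|$, and the subsets of $B\sm A$ are \emph{beyond} it.

An \emph{$s$-fan} from $z$ to $X$ consists of $s$ paths from $z$ to $X-z$, disjoint apart from $z$, with no internal vertices in $X$. We often use the augmenting form of Menger's theorem~\cite{Per}: if an $(s+1)$-fan exists, then the ends of any $s$-fan are among the ends of an $(s+1)$-fan. The same holds for disjoint paths between two sets.

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

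Call $(G,X)$ \emph{internally connected} if every vertex outside $X$ has an $|X|$-fan to $X$.

\begin{lem}\label{lem:clean}
Let $X_0\subseteq X\subseteq V(G)$ with $|X|=s$. Let $Y\neq\emptyset$ be a set of vertices outside $X$, each with an $s$-fan to $X$, such that $\sigma:=e(Y)+e(Y,X_0)-s|Y|\ge0$. Then $G$ has an internally connected rooted minor $(G',X)$ on $X\cup Y'$, where $\emptyset\ne Y'\subseteq Y$, in which either
\begin{itemize}
\item[(a)] $X_0=X$ and $e(Y')+e(Y',X)\ge s|Y'|+\sigma$, or
\item[(b)] $e(Y')+e(Y',X-x)\ge s|Y'|$ for some $x\in X$, and hence $e(Y')+e(Y',X)>s|Y'|$.
\end{itemize}
\end{lem}
\begin{proof}
We use induction on $v(G)$. Replace $Y$ by a nonempty subset maximizing $\sigma$. Then every $Y_1\subseteq Y$ is incident with at least $s|Y_1|$ edges of $G[Y\cup X_0]$. We may assume that there is a vertex $w\notin X\cup Y$, and that some $z\in Y$ has no $s$-fan in $G-w$. Then $z$ lies in a set $W$ disjoint from $X$ with $|N(W)|=s$ and $w\in N(W)$. Apply induction to $G[W\cup N(W)]$, with $N(W)$, $N(W)-w$ and $Y\cap W$ in place of $X$, $X_0$ and $Y$. Finally contract the paths from $N(W)$ to $X$ in the fan from $z$.
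\end{proof}

\begin{thm}[Wollan~\cite{Wol}]\label{thm:wollan}
If $G$ is $s$-connected and $e(G)>sv(G)-\binom{s+1}2$, then for every $s$-set $X$ there is a model of $K_{2,s}$ whose side of size $s$ is rooted at $X$.
\end{thm}

Such a model is a \emph{twin at $X$} if its two unrooted branch sets are adjacent. A twin on one side of a separation of order $k$ and a rooted $K_k$ on the other side form a $K_{k+2}$ minor.

\begin{lem}\label{lem:twin}
If $\sigma>0$ or $X_0\ne X$ in Lemma~\ref{lem:clean}, then $G$ has a twin at $X$.
\end{lem}
\begin{proof}
Take a counterexample with $v(G)$ minimum. By Lemma~\ref{lem:clean} we may assume that $V(G)=X\cup Y$ and $e(Y)+e(Y,X)>s|Y|$, and that no proper subset of $Y$ satisfies this inequality. So every nonempty $W\subseteq Y$ is incident with more than $s|W|$ edges. By minimality, $|N(W)|>s$ unless $W=Y$.

Apply Theorem~\ref{thm:wollan} after making $X$ a clique; the model does not use the new edges. Choose the model with the rooted sets $B_x$ $(x\in X)$ as small as possible in total. The other two sets $Y_1,Y_2$ may be taken to be distinct components of $G-\bigcup B_x$, as otherwise they extend to a twin. Let $P$ be a shortest path in $B_x$ from $x$ to a neighbour of $Y_1\cup Y_2$, say of $Y_1$. The components of $B_x-P$ adjacent to $Y_2$ can be moved to $Y_2$, and the others deleted. Hence $B_x=P$, and only its last vertex is adjacent to $Y_1$. Thus $|N(Y_1)|=s$, a contradiction.
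\end{proof}

Call a set $Z$ \emph{dense} if $|Z|\ge k$ and $e(Z)>k|Z|-\binom{k+1}2$. A minimal dense set has at least $k+2$ vertices and induces a graph of minimum degree greater than $k$.

\begin{lem}\label{lem:dense}
Let $Z$ be a minimal dense set, and let $(A,B)$ have separator $X$ of size $k$. If $Z\sm B\ne\emptyset$ and every vertex of $Z\sm B$ has a $k$-fan to $X$, then $G[A]$ has a twin at $X$.
\end{lem}
\begin{proof}
By induction on $|A\sm B|$ we may assume that $|N(W)|>k$ for every $W\subsetneq A\sm B$ meeting $Z$. If $X\subseteq Z$, then $Z\cap B$ is not dense, and Lemma~\ref{lem:twin} applies with $Y=Z\sm B$. Otherwise let $x\in X\sm Z$, and delete all edges from $x$ to $A\sm B$ except one, say $xx'$. We have $Z\sm B\ne\{x'\}$ by the degree bound. Our assumption shows that induction applies to $(A-x,B+x')$.
\end{proof}

In a model of $K_{k-1,n}$ we call the $k-1$ branch sets on one side \emph{hubs} and the other $n$ \emph{leaves}.

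\begin{lem}\label{lem:clique}
For every $m$ there exists $n$ with the following property. Suppose that $G$ has a model of $K_{k-1,n}$, and that no separation $(A,B)$ of order less than $k$ with $X\subseteq A$ has $m$ leaves beyond it. Then $G$ has a model of $K_k$ in which every branch set meets $X$.
\end{lem}
\begin{proof}
For $j=0,\dots,k-1$ we find a submodel with many leaves and $j$ disjoint paths from $X$ which meet it only in their ends $r_1,\dots,r_j$, these lying in distinct hubs. Call those hubs \emph{taken}. For each leaf, mark one of its neighbours in each hub. By pruning the hubs and extending the paths we may assume that the hub of $r_i$ is a tree rooted at $r_i$, that each of its vertices has a marked descendant (possibly itself), and that $r_i$ is marked or has two children.

There are $k$ disjoint paths from $X$ to the submodel. So there are $j+1$ such paths with ends $r_1,\dots,r_j$ and a new end $r$. Suppose that $r$ lies in a taken hub. Split that hub into the descendants of $r$ and the rest. Both parts contain marked vertices. Keep a part adjacent to at least half of the leaves as the hub, and extend the path ending in the other part, through that part, to a leaf.

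We may thus assume that the new path ends in a leaf or in a hub which is not taken. If $j<k-1$, it can be continued to a hub which is not taken at the cost of one leaf, completing the step. If $j=k-1$, then the new path, its leaf and the discarded part of a hub, if any, form a set adjacent to all the hubs. Further leaves make the hubs pairwise adjacent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $k\ll m_1\ll m_2\ll m_3\ll n$, and suppose that $G$ has no $K_{k+2}$ minor.

\claim{1} There are two models of $K_{k-1,m_3}$, a set $K$, and at most two disjoint connected sets $C_i$ avoiding $K$ and both models, such that $K\cup\bigcup C_i$ separates the leaves of one model from those of the other. Moreover, either $|K|$ plus the number of sets $C_i$ is at most $k$, or $|K|=k-1$ and $K$ is not a clique.

\medskip
A tree with many marked vertices contains a subdivided star or a comb with many marked ends. Apply this to each hub, adding the arms of the star or the teeth of the comb to the leaves, and then apply the Erd\H{o}s--Szekeres theorem. We retain many leaves, and each hub is now a single vertex or a path along which the leaves attach in a common order. Let $K$ be the set of single-vertex hubs. The graph $G-K$ is connected. We partition it into $k+2$ connected parts, each of which, together with $K$, contains a model with $m_3$ leaves.

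If some hub is a path, cut the model into intervals and extend them. Otherwise take a spanning tree of $G-K$ in which the leaves of the model induce subtrees, and mark one vertex in each of them. A comb gives the required partition. A star gives a model of $K_{k,m}$, with $m$ large, whose hubs are the vertices of $K$ and the centre $c$. Its leaves lie in different components of $G-K-c$, since joining two of them gives $K_{k+2}$. In this case the claim holds with $K+c$ and no sets $C_i$.

Let $Q$ be obtained from $G-K$ by contracting the parts. If $Q$ is a tree, use a cutvertex as $C_1$. If $Q$ has a cycle, then $K$ is not a clique of size $k-1$, as otherwise $G$ has a $K_{k+2}$ minor. Choose nonadjacent $u,v\in V(Q)$. If at most two components of $Q-u-v$ are adjacent to both, use these components as the sets $C_i$. Otherwise use $u$ and $v$. This proves Claim 1.

\medskip
We contract the sets $C_i$ one edge at a time, and continue to call the graph $G$. We maintain a minimal dense set $Z$ such that
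\begin{equation}\label{e:inv}
\text{no separation $(A,B)$ of order less than $k$ with $Z\not\subseteq B$ has a leaf beyond it.}
\end{equation}
Initially any minimal dense set will do. Suppose that a separation $(A,B)$ of order at most $k+1$ has $m$ leaves of one model beyond it. Each hub meets $B$ in at most $k+1$ components, so $G[B]$ contains a submodel with at least $m/(k+1)^{k-1}$ of these leaves. This allows us to use Lemma~\ref{lem:clique} in $G[B]$.

\claim{2} No separation $(A,B)$ of order at most $k$ with $Z\not\subseteq B$ has $m_1$ leaves of one model beyond it.

\medskip
Indeed, by (\ref{e:inv}), Lemma~\ref{lem:dense} would give a twin in $G[A]$, and Lemma~\ref{lem:clique} with $m=1$ would give a rooted $K_k$ in $G[B]$.

\claim{3} Let $(A,B)$ have separator $X$ of size $k+1$ and have $m_2$ leaves of one model beyond it. Suppose that $Y=Z\sm B\ne\emptyset$. Then $X\subseteq Z$, and for every $a\in X$ outside the models
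$$e(Y)+e(Y,X)\le k|Y|+\mu(a),$$
where $\mu(a)$ is the number of non-neighbours of $a$ in $X-a$.

\medskip
By Claim 2 every vertex of $Y$ has a $(k+1)$-fan to $X$. By Claim 2 and Lemma~\ref{lem:clique} with $m=m_1$, for every $a\in X$ there is a $K_k$ in $G[B]$ rooted at $X-a$. If $a\notin Z$, Lemma~\ref{lem:dense} applied in $G-a$ supplies a twin, a contradiction. Hence $X\subseteq Z$.

If $a$ is outside the models, the rooted $K_k$ can be found in $G[B]-a$. Suppose that the inequality fails. Then $W=Y+a$ satisfies $e(W)+e(W,X-a)>k|W|$. Take a minimal subset $W$ with this property. If it contains $a$, then $a$ has more than $k$ neighbours in $Y\cup X$, and therefore has a $k$-fan to $X-a$ in $G[A]$. Lemma~\ref{lem:twin} gives a twin at $X-a$ in $G[A]$, a contradiction.

\claim{4} If an edge $ab$ avoids both models, then $G/ab$ has a dense set satisfying (\ref{e:inv}).

\medskip
Suppose that the image of $Z$ violates (\ref{e:inv}). We obtain a separation of $G$ of order at most $k$ with $a,b$ in its separator. Some hub of the relevant model avoids the separator, so all but $k$ leaves of that model are beyond the separation. This contradicts Claim 2. It remains to find a dense subset of the image.

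We may assume that $a,b\in Z$ and that the set $U$ of their common neighbours in $Z$ has size at least $k$. In $G-a-b$ there is no model of $K_k$ with all branch sets meeting $U$. By Lemma~\ref{lem:clique}, $G$ has a separation $(A,B)$ of order at most $k+1$ with $U\subseteq A$, with $a,b$ in its separator $X$, and with $m_2$ leaves beyond it. Here $Y=Z\sm B$ meets $U$. So $|X|=k+1$ and Claim 3 applies. Deleting $Y$ from $Z$ loses at most $k|Y|+\mu(a)$ edges. Contracting $ab$ then loses at most $k-\mu(a)$ more, as the remaining common neighbours lie in $X$. At least $k$ vertices remain, and they form a dense set.

\medskip
When all the sets $C_i$ have been contracted, we have a separator $X$ with $m_3$ leaves on each side. As $|Z|\ge k+2$, Claim 2 gives $|X|=k+1$. So $X=K\cup\{c_1,c_2\}$, where $c_i$ is the contracted set $C_i$, and $K$ is not a clique. Hence $e(X)+\mu(c_1)+\mu(c_2)\le\binom{k+1}2$. Applying Claim 3 with $c_1$ on one side and $c_2$ on the other, we get
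$$e(Z)\le k(|Z|-k-1)+\binom{k+1}2=k|Z|-\binom{k+1}2,$$
a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

\subsubsection*{Chains.}

A \emph{chain} is a sequence of separations $(A_i,B_i)$ with $A_i$ increasing and $B_i$ decreasing. For $i<j$ the graph $G[B_i\cap A_j]$ is a \emph{patch}. Its \emph{left} and \emph{right ends} are the vertices of the two separators, and its other vertices form its \emph{interior}. The patch is \emph{basic} if $j=i+1$. The \emph{length} of the chain is the number of basic patches.

Suppose that all the separations have order $q$, and that $q$ disjoint paths, called \emph{lanes}, join the first separator to the last. Each lane has one left and one right end in every patch, and it is \emph{trivial} there if these coincide. A \emph{linkage} of a patch is any set of $q$ disjoint paths from its left ends to its right ends. A \emph{strand} is a component of the patch minus its trivial lanes, together with the trivial lanes adjacent to that component. A \emph{pattern} is a minor on at most $2q+1$ vertices with a record of which ends lie in which branch sets.

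The \emph{type} of a patch lists its trivial lanes and, for each strand containing a nontrivial lane, the lanes and patterns of that strand. The chain is \emph{regular} if all its patches, basic or not, have the same type. The number of types is bounded in terms of $q$. So by Ramsey's theorem every long enough chain with lanes has a long regular subchain.

We need tangles~\cite{RS10}, and the following theorem.

\begin{thm}[Marx, Seymour and Wollan~\cite{MSW}]\label{thm:grid}
For all $g\ge s$ there exists $\theta$ with the following property. Let $\mathcal T$ be a tangle of order at least $\theta$, and let $Z$ be an $s$-set such that no $(A,B)\in\mathcal T$ of order less than $s$ has $Z\subseteq A$. Then there is a model of the $g\times g$ grid in which the first $s$ branch sets along one side each contain a vertex of $Z$.
\end{thm}

\begin{lem}\label{lem:chain}
For every $b$ and every function $\psi$ there exists $m$ with the following property. Let $G$ be $k$-connected, let $Y_1,\dots,Y_m$ be disjoint connected sets of size at most $b$, and let $K_0$ be a set of at most $b$ further vertices, each adjacent to every $Y_i$. Then some minor $G'$ of $G$ has a regular chain of some order $q$ and length at least $\psi(q)$ such that:
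\begin{itemize}
\item[(a)] the vertices of $K_0$ are trivial lanes, and each basic patch has a chosen set $Y_i$ in its interior, with all its edges inside $Y_i$ and to $K_0$;
\item[(b)] no two vertices from different chosen sets are separated in $G'$ by fewer than $k$ vertices;
\item[(c)] if $I$ lies in the interior of a patch and $|N_{G'}(I)|\le k$, then some $I'\subseteq I\cap V(G)$ with $|N_G(I')|\le k$ contains all but at most $k$ of the vertices of $I$ in the chosen sets.
\end{itemize}
\end{lem}
\begin{proof}
Let $\psi'$ grow much faster than $\psi$. It suffices to find a chain of order at most $q$ and length $\psi'(q)$, for some $q$, with a set $Y_i$ in the interior of each basic patch, satisfying (b) and (c). Indeed, divide such a chain into long blocks with gaps between them. If no block has $q$ lanes, then Menger's theorem gives a separation of smaller order in each block, and we repeat with $q-1$. Once we have lanes we pass to a regular subchain. After its first and last separations are dropped, $K_0$ lies in every separator.

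Put $s=(k+2)b$ and choose $n_s\ll\dots\ll n_1\ll\theta\ll m_L\ll\dots\ll m_0=m$, where $L=\psi'(2\theta)$. Suppose that $(A_j,B_j)$ has order at most $2\theta$ and has $m_j$ of the sets $Y_i$ beyond it. Suppose also that some $(A,B)$ of order less than $\theta$ has $m_{j+1}$ of these sets strictly on each side. By symmetry $B\sm A$ contains at most half of $A_j\cap B_j$, and we continue with $(A_j\cup A,B_j\cap B)$. If this succeeds $L$ times, starting from $(\emptyset,V(G))$, we are done with $G'=G$.

Otherwise we keep only the $m_j$ sets at which the process stops. The separations $(A,B)$ of order less than $\theta$ with fewer than $m_{j+1}$ of them in $A\sm B$ form a tangle $\mathcal T$. Let $r(X)$ be the least order of $(A,B)\in\mathcal T$ with $X\subseteq A$. On the small sets considered below $r$ is submodular. Among the separations attaining $r(X)$ there is a unique one with $A$ largest and $B$ smallest, the \emph{closure} of $X$.

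Start with $Y_i^+=Y_i\cup K_0$, and repeat the following $k$ times for each $z\in Y_i$. If $z$ is in the separator of the closure of $Y_i^+$, add to $Y_i^+$ a neighbour $w$ of $z$ beyond the closure. This raises $r$ by one, so the old separator together with $w$ is joined to the new separator by disjoint paths. Hence $z$ gains a path to the separator each time, for as long as it stays in the separator. Consequently, in the closure $(A,B)$ of any small superset of $Y_i^+$, each $z\in Y_i$ has a $k$-fan to $A\cap B$ in $G[A]$. (If $z\notin B$, this follows from $k$-connectivity.) Note that $|Y_i^+|\le s$.

For a set $J$ of indices write $r(J)=r(\bigcup_{i\in J}Y_i^+)$. Begin with a singleton $J_0$ and $d=s$, and maintain $r(J_0+i)\le r(J_0)+d$ for all $i$. Take a maximal $J$ of size at most $n_d$ with
$$r(J_0\cup J)=r(J_0)+d|J|.$$
If $|J|<n_d$, replace $J_0$ by $J_0\cup J$ and $d$ by $d-1$. We cannot reach $d=0$, as the closure for $J_0$ would then contain every $Y_i$. So we stop with $d\ge1$ and $|J|=n_d\gg r(J_0)$.

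Let $(A^0,B^0)$ and $(A^i,B^i)$ be the closures for $J_0$ and for $J_0+i$, and let $K=A^0\cap B^0$. By submodularity $A^i\cap A^{i'}=A^0$ and $B^i\cup B^{i'}=B^0$ for distinct $i,i'\in J$. After discarding at most $2|K|$ indices, we have $A^i\cap B^i=K\cup P_i$, where $|P_i|=d$ and $Y_i\cup P_i\subseteq A^i\sm A^0$. In particular $K_0\subseteq K$. The separation $(A,B)=(\bigcup A^i,\bigcap B^i)$ has separator $Z=K\cup\bigcup P_i$, of size $r(J_0\cup J)$.

Thus Theorem~\ref{thm:grid} applies to $Z$. The rest of the grid is connected and has a private connection to each vertex of $Z$, so it lies in $B\sm A$. By contracting in $G[B]$ we obtain a grid with $k+1$ rows, with a different column attached to each vertex of $Z$.

Number each $P_i$ from $1$ to $d$. By Ramsey's theorem we may keep many indices so that the relative order of the columns of $P_i\cup P_{i'}$ is the same for all $i<i'$. Let $G'$ consist of the grid and the graphs $G[A^i\cap B^0]$ for the kept indices, with their attaching edges. Give $A^i\sm A^0$ the index $i$, and give each column the index of the nearest column attached to a kept $P_i$. For each $i$, the columns of index at most $i$ and those of larger index form at most $2d$ intervals in all, by the uniformity of the order. Cutting after each index therefore gives a chain of order at most $|K|+2d(k+1)$, as long as we require. Drop its last separation, so that no patch contains a whole row in its interior.

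Every vertex of a chosen set has a $k$-fan leading to distinct columns, and any $k$ vertices miss a row. This gives (b). In (c), some row avoids $I\cup N(I)$, so the column of each vertex of $I\cap Z$ meets $N(I)$. Hence $I'=I\cap(A\sm B)$ is as required.
\end{proof}

\subsubsection*{Switches.}

Fix a regular chain, and follow through it one strand with a nontrivial lane. For now we consider only the lanes of this strand. Patterns in consecutive patches can be glued, and by regularity the result is again a pattern of every patch. In particular the permutations induced by linkages form a group. So if a pattern contains a linkage, we can undo its permutation. We do this without comment, naming paths by their left ends.

Two lanes \emph{touch} if there are disjoint connected sets joining the two ends of every lane such that the sets of these two lanes are adjacent. Let $F$ be one of $K_{2,2}$, $K_{3,3}$ and $K_{3,3}^-$, where $K_{3,3}^-$ is $K_{3,3}$ minus an edge. An \emph{$F$-switch} on two or three lanes is a model of $F$ with its sides rooted at their left and right ends, together with disjoint paths, avoiding the model, which join the two ends of every other lane.

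A $K_{2,2}$-switch shows that its lanes touch and can be transposed. Conjugating by transpositions, we see that being equal or having a $K_{2,2}$-switch is an equivalence relation on lanes. Every linkage permutes its \emph{classes}. The lanes of a class $T$ can be permuted arbitrarily while the other lanes are fixed. So a lane outside $T$ which touches one lane of $T$ touches all of them. We call it a \emph{neighbour} of $T$.

\begin{lem}\label{lem:wheel}
Suppose that sufficiently many basic patches, in terms of $k$ and $q$, have a specified interior vertex in the strand, and that no two of these vertices are separated by fewer than $k$ vertices. Let $T$ be a class of size $t\ge2$ with $\ell$ neighbours. Then there is a $K_{k+2}$ minor in each of the following cases:
\begin{itemize}
\item[(i)] $2t+\ell>k$;
\item[(ii)] $2t+\ell=k$, the neighbours of $T$ pairwise touch, and either $t$ is even or $T$ has a $K_{3,3}^-$-switch;
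\item[(iii)] $2t+\ell=k$ and $T$ has a $K_{3,3}$-switch.
\end{itemize}
\end{lem}
\begin{proof}
In cases (i) and (ii) let $u=\max\{0,k-t-\ell\}$ and $M=t+u+2$. In case (iii) let $u=t-1$ and $M=2t+2$. Then $M+\ell\ge k+2$.

Choose a long middle section of the strand, with many specified vertices on both sides. Call the lanes other than $T$ and its neighbours \emph{spare}. Delete the middle section, except for the spare lanes, kept as bare paths, and the ends of $T$. We claim that $u$ disjoint \emph{return paths} join the left ends of $T$ to its right ends in what remains of the graph.

Suppose that a set $\Sigma$ of fewer than $u$ vertices separates these ends. On each side choose a basic patch with a specified vertex in which the strand, minus its trivial lanes, avoids $\Sigma$ and the middle section. Call these connected sets $D$ and $D'$. As $u\le t$, they are joined to left and right ends of $T$, respectively, along lanes avoiding $\Sigma$. Let the strand have $q_0$ lanes, and take $k$ internally disjoint paths between the two specified vertices. At least $k-q_0$ of them avoid the $q_0$ vertices of the strand in a fixed middle separator. Each of these contains a $D$--$D'$ path whose interior avoids the strand between $D$ and $D'$. With the $q_0-t-\ell$ spare lanes we have at least $u$ internally disjoint $D$--$D'$ paths. One avoids $\Sigma$, a contradiction.

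We now build the minor in the middle section, always joining the two ends of each lane outside $T$. This preserves the return paths, and the neighbours of $T$ give $\ell$ branch sets. On $T$ we build connected sets $Q_1,\dots,Q_{M+u}$ from left to right, with $t$ consecutive sets present at a time. A \emph{$g$-move at $i$} ends $Q_i,\dots,Q_{i+g-1}$ and starts $Q_{i+t},\dots,Q_{i+t+g-1}$. A $1$-move cuts a lane at an edge. A $2$-move or $3$-move uses a switch, with the missing edge of $K_{3,3}^-$ placed between $Q_i$ and $Q_{i+t+2}$. Between moves we make the present sets adjacent to each other and to the neighbours of $T$. We also permute $T$ so that the return paths join $Q_i$ to $Q_{M+i}$ for $i\le u$. This leaves $M$ branch sets.

The sets $Q_i,Q_j$ are adjacent whenever $0<|i-j|\le t$. Call $i$ \emph{good} if $Q_i$ is adjacent to $Q_{i+t+1}$. A $2$-move at $i$ makes $i$ good, and a $3$-move at $i$ makes $i$ and $i+1$ good. We list the remaining requirements and the moves which meet them. All other moves are $1$-moves.

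In case (i) we have $u<t$ and only need $u+1$ to be good, so one $2$-move suffices.

In case (ii) we need $t+1$ to be good, and one of $i$ and $i+t+1$ to be good for each $i\le t$. For even $t$ use $2$-moves at $1,3,\dots,2t+1$. For odd $t$ use a $3$-move at $t+1$, and $2$-moves at $2,4,\dots,t-1$ and at $t+4,t+6,\dots,2t+1$.

In case (iii) a $3$-move at $t$ makes $t$ and $t+1$ good and joins $Q_t$ to $Q_{2t+2}$. We also need one of $i$ and $i+t+1$ to be good for each $i<t$. For odd $t$ use $2$-moves at $1,3,\dots,t-2$ and at $t+3,t+5,\dots,2t$. For even $t$ use a $3$-move at $1$, and $2$-moves at $4,6,\dots,t-2$ and at $t+4,t+6,\dots,2t$.

It remains to make the neighbours of $T$ pairwise adjacent. In case (ii) they touch. Otherwise $u<t$, so we may leave one lane of $T$ free for a long initial stretch, and use pieces of it to join them.
\end{proof}

\subsubsection*{Bands and pockets.}

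A \emph{band} is a linearly ordered set of vertices in which every vertex but the first has an earlier neighbour and every vertex but the last has a later neighbour; that is, an $st$-numbered set. Each of its vertices is joined to the first and to the last by monotone paths. Given a family of disjoint bands, an \emph{ear} of one of them is the nonempty interior of a path between two of its vertices $u<v$, provided that this interior avoids all the bands. Inserting the ear immediately after $u$ gives a larger band.

Two disjoint paths between two bands, internally disjoint from all the bands, \emph{cross} if their ends occur in opposite orders. If no two edges between two bands cross, then these edges form a forest.

A \emph{configuration} consists of a graph with no $K_{k+2}$ minor, disjoint $t$-sets $R,R'$ with $t\ge1$, a family of $t+\ell$ disjoint bands, a vertex set $S$, and an integer $j$ with $2t+\ell\le j\le k$. Of the bands, $t$ run from $R$ to $R'$ and are called \emph{inner}, and $\ell$ are called \emph{outer}. The set $S$ lies in the inner bands and avoids $R\cup R'$. A \emph{system} is any family of disjoint bands consisting of $t$ bands from $R$ to $R'$ and $\ell$ bands obtained from the outer bands by repeatedly inserting ears. We require the following.
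\begin{itemize}
\item[(C1)] Every vertex of $S$ has a $j$-fan to the union of $R$, $R'$ and the outer bands.
\item[(C2)] A connected set disjoint from a system is adjacent to at most $j-2$ of its bands.
\item[(C3)] Let $u<v$ lie in an outer band of a system. If $t+1$ disjoint paths from $R+u$ to $R'+v$ have no other vertices in its outer bands, then one of them joins $u$ to $v$.
\end{itemize}
By (C3), no two paths between an inner and an outer band cross. Define
$$\Phi(S)=e(S)+e(S,R)+\sum_{L\text{ outer}}|N(L)\cap S|.$$

A \emph{pocket} is a set $I$ which meets $S$, avoids $R\cup R'$ and the outer bands of some system, and has the following properties. Its neighbourhood consists of disjoint $t$-sets $X,X'$ and one vertex $h_i$ from each of these outer bands. There are $t$ disjoint paths from $R$ to $R'$ avoiding these bands, each visiting $X$ and then $X'$, and lying in $I$ exactly between those visits. Finally, each vertex of $I$ is avoided by some $t$ disjoint $X$--$X'$ paths in $X\cup I\cup X'$. By (C1), pockets exist only if $j=2t+\ell$, and every vertex of $S\cap I$ has a $j$-fan to $N(I)$.

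The pocket is \emph{heavy} if some $S'\subseteq(S\cup R)\cap(X\cup I\cup X')$ meeting $I$ satisfies
\begin{equation}\label{e:heavy}
e(S')-e(S'\cap X)+e(S'\cap I,\{h_1,\dots,h_\ell\})\ge j|S'\cap I|+2t|S'\cap X'|.
\end{equation}

The next two theorems are proved in Sections~\ref{sec:count} and~\ref{sec:pocket}.

\begin{thm}\label{thm:count}
There exists $\delta=\delta(k)>0$ such that every configuration with no heavy pocket satisfies $\Phi(S)\le j|S|-\delta c$, where $c$ is the least number of single vertices and pockets covering $S$.
\end{thm}

\begin{thm}\label{thm:pocket}
Let $t\ge3$ and $\eta\in\{0,1\}$. Let $X,X'$ be disjoint $t$-sets joined by $t$ disjoint paths in a graph $D$. Let $S\subseteq V(D)$, and suppose that $Y=S\sm(X\cup X')$ is nonempty and that each of its vertices has a $2t$-fan to $X\cup X'$. Suppose that
$$e(S)-e(S\cap X)-e(S\cap X')\ge(2t+\eta)|Y|+\tfrac{3t+1}2|S\cap X'|.$$
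Then $D$ has $t-3$ disjoint $X$--$X'$ paths and, disjoint from them, a model of $K_{3,3}^-$ (if $\eta=0$) or $K_{3,3}$ (if $\eta=1$) whose sides are rooted at the remaining vertices of $X$ and of $X'$.
\end{thm}

For $t=2$ we use the rooted form of the extremal theorem for $3$-linked graphs.

\begin{thm}[Thomas and Wollan~\cite{TW}]\label{thm:TW}
Let $(G,X)$ be internally connected with $|X|=6$, and let $Y=V(G)\sm X$. If $e(Y)+e(Y,X)\ge5|Y|+4$, then for every partition of $X$ into pairs there are three disjoint paths joining the pairs.
\end{thm}

\subsubsection*{Completing the proof.}

Fix $n$ and put $\delta'=\delta/n$. A \emph{cell} of a patch is either a single vertex, or a connected set $I$ in the interior such that $|N(I)|\le k$ and each vertex of $I$ is avoided by some linkage. Let $\|S\|$ be the least number of cells covering $S$. A set $S$ in the interior is \emph{rich} if
$$e(S)+e(S,K)>k|S|-\delta'\|S\|,$$
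where $K$ is the set of trivial lanes.

\begin{lem}\label{lem:rich}
Suppose that sufficiently many basic patches of a regular chain, in terms of $k$, $n$ and its order, contain rich sets, and that no two vertices from different rich sets are separated by fewer than $k$ vertices. Then there is a $K_{k+2}$ minor or a $K_{k-1,n}$ minor.
\end{lem}
\begin{proof}
Suppose not. Each vertex of a rich set has a $k$-fan to the ends of its patch. As $\|\cdot\|$ is subadditive, we may assume that each rich set lies in one strand, and that all these strands have the same lanes. One of the lanes is nontrivial, as otherwise we get $K_{k,n}$. Fix one such strand, with rich set $S$.

Consider any disjoint connected sets joining the left ends to the right ends. No further connected set is adjacent to $k-1$ of them, since repeating this pattern gives $K_{k-1,n}$. Similarly, no nontrivial lane touches $k-1$ others.

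Extend the lanes to bands by inserting ears for as long as possible. Each remaining component has at most one neighbour in each band, and so fewer than $k$ neighbours in all. Thus the bands cover $S$.

Two crossing edges between two bands give a $K_{2,2}$-switch: split each band between the ends of these edges. Hence, for bands $L,L'$ in different classes,
$$e(S\cap L,S\cap L')\le|S\cap L\cap N(L')|+|S\cap L'\cap N(L)|.$$
For a class $T$ of nontrivial lanes let $S_T$ be the part of $S$ in its bands. Define $\Phi(S_T)$ by regarding the bands of $T$ as inner and those of its neighbours as outer. Then $\sum_T\Phi(S_T)\ge e(S)+e(S,K)$, so some $T$ satisfies
\begin{equation}\label{e:T}
\Phi(S_T)>k|S_T|-\delta'\|S_T\|.
\end{equation}
Let $T$ have size $t$ and $\ell$ neighbours. Then $2t+\ell\le k$, by Lemma~\ref{lem:wheel}(i) if $t\ge2$, and because $\ell\le k-2$ if $t=1$.

Delete the bands which are neither inner nor outer. We claim that we obtain a configuration with $j=k$. A path from $S_T$ can first meet the bands outside $T$ only in a neighbour of $T$, which gives (C1). We have already checked (C2). Suppose that (C3) fails for the outer band of a lane $y$. If $t\ge2$, we get a linkage whose permutation moves $y$ and fixes all lanes outside $T+y$. It maps $T$ to a class meeting $T$ and containing $y$, which is impossible. If $t=1$, we have disjoint paths from $R$ to $v$ and from $u$ to $R'$. The inner band contains a path between them. Splitting the outer band between $u$ and $v$ now gives a $K_{2,2}$-switch, again a contradiction.

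In a pocket, the components meeting $S_T$ are cells with the same $k$ neighbours, so there are fewer than $n$ of them. By (\ref{e:T}) and Theorem~\ref{thm:count} there is a heavy pocket $I$, and $2t+\ell=k$. Let $S'$ satisfy (\ref{e:heavy}), and put $Y=S'\cap I$. Any rooted model in $I\cup N(I)$ extends along the bands and paths outside the pocket to a pattern of the strand.

Suppose that $t=1$. Apply Lemma~\ref{lem:twin} with root set $N(I)$, taking $X_0$ to consist of the vertices $h_i$ and the roots in $S'$. By (\ref{e:heavy}) we have $\sigma\ge0$, and $\sigma\ge1$ if $X_0=N(I)$. One set of the twin carries the lane $T$. The other is adjacent to this lane and to its $k-2$ neighbours, contrary to the second paragraph of the proof.

Suppose that $t=2$. Given two neighbours $a,b$ of $T$, delete the other vertices $h_i$, and apply Lemma~\ref{lem:clean} in the same way to the six remaining roots. Now $\sigma\ge0$, and $\sigma\ge3$ if $X_0$ contains all six. In outcome (b) we have $|Y'|\ge3$. So in both outcomes at least $5|Y'|+4$ edges are incident with $Y'$. Theorem~\ref{thm:TW} gives an $h_a$--$h_b$ path disjoint from two $X$--$X'$ paths. Hence $a$ and $b$ touch, and Lemma~\ref{lem:wheel}(ii) applies.

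Finally, suppose that $t\ge3$. Then (\ref{e:heavy}) gives the hypothesis of Theorem~\ref{thm:pocket} on $X\cup I\cup X'$ with $\eta=0$, so $T$ has a $K_{3,3}^-$-switch. If every two vertices $h_a,h_b$ have a common neighbour in $I$, then the neighbours of $T$ pairwise touch, since each vertex of $I$ can be avoided. In this case Lemma~\ref{lem:wheel}(ii) applies. Otherwise each vertex of $Y$ misses some $h_i$. Then we may take $\eta=1$, and Lemma~\ref{lem:wheel}(iii) applies.
\end{proof}

\begin{lem}\label{lem:small}
For all $\lambda,\varepsilon>0$ there exists $b$ such that every non-null graph $H$ with no $K_{k+2}$ minor and $e(H)\ge(\lambda+\varepsilon)v(H)$ has a subgraph $H'$ with $v(H')\le b$ and $e(H')>\lambda v(H')$.
\end{lem}
\begin{proof}
Let $f(v)=(\lambda+\varepsilon)v-\varepsilon v^{2/3}$, and take a minimal subgraph $H'$ with $e(H')>f(v(H'))$. Suppose that $v=v(H')$ is large. By the separator theorem~\cite{AST}, $H'$ is the union of proper subgraphs on $v_1,v_2\ge v/3$ vertices with $v_1+v_2\le v+O_k(\sqrt v)$. Then $f(v_1)+f(v_2)\le f(v)$, a contradiction.
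\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume that $G$ has no $K_{k+2}$ minor. We prove the conclusion whenever $G$ has an induced subgraph $H$, large in terms of $k$, $n$ and $C'$, such that
\begin{equation}\label{e:H}
\text{every $W\subseteq V(H)$ is incident with at least $k|W|-C'$ edges of $H$.}
\end{equation}
This suffices. A subgraph maximizing $e(H)-kv(H)$ satisfies (\ref{e:H}) with $C'=0$. If it is not large enough, then the maximum is bounded, and $H=G$ satisfies (\ref{e:H}) with a bounded $C'$.

Fix a $k$-set $X$ in $G$. Every nonempty $W\subseteq V(G)\sm X$ has $|N(W)|\ge k$. Call $W$ a \emph{side} if equality holds. By submodularity, a nonempty intersection of two sides is a side. Let the \emph{weight} of $W$ be $|W\cap V(H)|$. Choose $L$ large and $N_L\ll\dots\ll N_1\ll v(H)$. Start with $W_1=V(G)\sm X$. For as long as possible, choose a side $W_{i+1}\subset W_i$ whose weight is at least $N_{i+1}$ and is smaller than that of $W_i$.

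Suppose first that we reach $W_L$. The separations $(V(G)\sm W_i,W_i\cup N(W_i))$ form a chain with $k$ lanes, by $k$-connectivity. Pass to a long regular subchain, with trivial lanes $K$. Let $h>(2k^2+C')/\delta'$ be an integer, and merge the basic patches in groups of $h+2$. In each group let $S$ consist of the vertices of $H-K$ in the middle $h$ patches. By (\ref{e:H}),
$$e(S)+e(S,K)\ge k(|S|-2k)-C'.$$
Every linkage contains all the vertices of the old separators, and each old patch has a vertex of $H$ outside its left separator. Hence $\|S\|\ge h$. So $S$ is rich, and Lemma~\ref{lem:rich} applies.

Suppose now that the process stops at $W_i$. Put $\varepsilon=\delta'/(N_{i+1}+k)$. By (\ref{e:H}), the part of $H$ in $W_i\cup N(W_i)$ has at least $k-\varepsilon/3$ edges per vertex. Repeated use of Lemma~\ref{lem:small} gives many edge-disjoint subgraphs of it, of bounded size, each with more than $k-\varepsilon$ edges per vertex. Pass to a large sunflower of their vertex sets. Discard the few subgraphs with an edge in the kernel or with a petal meeting $N(W_i)$. Choose a suitable component of each petal, and apply the pigeonhole principle to its neighbours in the kernel. We obtain a set $K_0$ and many sets $Y\subseteq W_i\cap V(H)$ as in Lemma~\ref{lem:chain}, each with
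$$e(Y)+e(Y,K_0)>(k-\varepsilon)|Y|.$$

Apply that lemma, and consider a basic patch whose interior avoids $X$, with chosen set $Y$. Let $I$ be a cell containing more than $k$ vertices of $Y$, and let $I'$ be given by Lemma~\ref{lem:chain}(c). Then $I'\cap W_i$ is a side which misses the other chosen sets, so its weight is less than $N_{i+1}$. Thus $|I\cap Y|\le N_{i+1}+k$ for every cell $I$. It follows that $\delta'\|Y\|\ge\varepsilon|Y|$, so $Y$ is rich. Again Lemma~\ref{lem:rich} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

We use induction on $t$, decreasing $\delta$ at each of the at most $k$ levels. Let $\delta_0$ be valid for smaller $t$. We repeatedly enlarge the outer bands and shrink $S$, keeping a configuration. The \emph{cost} of a step is the resulting decrease in $\Phi(S)$.

A step is possible if some $t$ disjoint bands from $R$ to $R'$ avoid both the outer bands and an ear of an outer band. Choose such new inner bands with as many vertices as possible. Let $U$ be the set of vertices outside the new inner bands and the outer bands, and let $Z=S\cap U$. By maximality,
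\begin{equation}\label{e:ears}
\text{every inner ear meets every outer ear.}
\end{equation}
The step inserts one outer ear $Q$ and removes $Z$ from $S$. In Claims 1--5 we consider the system just before $Q$ is inserted.

\claim{1} If there is no inner ear, then the cost is at most $(j-\delta_0)|Z|$.
\begin{proof}
Let $W$ be a component of $U$ meeting $Z$. It has at most $t$ neighbours in the new inner bands, which we call its attachments. Suppose that $r$ of the old inner bands meet $W$. Each of them contains at least two attachments, so $1\le r\le t/2$.

Delete the other old inner bands. In each of the $r$ remaining ones, the first and last attachments have monotone paths to $R$ and $R'$ avoiding $W$. So every vertex of $Z\cap W$ retains a fan of size at least $j-(t-2r)\ge2r+\ell+2$. We obtain a configuration on $Z\cap W$ with $r$ inner bands, no pockets, and parameter $j'=\max\{2r,3\}+\ell$. By induction its value of $\Phi$ is at most $(j'-\delta_0)|Z\cap W|$. The edges to the attachments contribute at most $t|Z\cap W|$ more. This suffices if $t\ge3$, as then $j'+t\le j$.

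If $t=2$, there are just two attachments $a<b$, both in the same old band. Apply induction instead to $W\cup\{a,b\}$ and the outer bands, with $\{a\}$ and $\{b\}$ in place of $R$ and $R'$. The edges to $a$ are now counted in $\Phi$, and $j'+1\le j$.

Finally, inserting $Q$ does not decrease $\Phi$.
\end{proof}

Assume for Claims 2--5 that there is an inner ear and that $Z\ne\emptyset$.

\claim{2} Each $z\in Z$ lies on an inner ear $E_z$ and an outer ear $Q_z$ with $E_z\cap Q_z=\{z\}$.
\begin{proof}
Insert inner ears for as long as possible. By (\ref{e:ears}) no ear of either kind remains. So each remaining component has at most $t+\ell<j$ neighbours and does not contain $z$. A monotone path through $z$ in its enlarged band therefore contains an inner ear through $z$. In the same way $z$ lies on an outer ear.

The sets of ends of $j$-fans from $z$ to the bands are the bases of a matroid. Some basis has two vertices in one inner band, and some basis has two vertices in one outer band. Pass from the former to the latter by single exchanges, and take the first basis with two vertices in one outer band. Each basis meets at most $j-2$ bands by (C2), so this basis still has two vertices in one inner band. Its fan contains the required ears.
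\end{proof}

By (\ref{e:ears}), $Z$ lies in a single component of $U$. Let $\nu$ be the number of bands adjacent to this component. Let $B$ be a $2$-connected block of it. An ear meeting $B$ does so in a path, whose one or two ends we call its \emph{terminals}. A \emph{position} of $u\in B$ on a band is a vertex of that band joined to $u$ by a path with interior in $U\sm B$. Such paths from different vertices of $B$ are disjoint within $U$.

\claim{3} An inner ear and an outer ear which both meet $B$ have a common terminal. Moreover, $|Z\cap B|\le4$.
\begin{proof}
Suppose that the terminal sets are disjoint. If one is a single vertex, reroute the other ear in $B$ to avoid it, contrary to (\ref{e:ears}). So there are four terminals. By Menger's theorem at least two of their three pairings are realized by disjoint paths in $B$. But one pairing gives disjoint ears, and another gives crossing paths. This proves the first assertion.

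For $z\in Z\cap B$, the terminal sets of $E_z$ and $Q_z$ can thus be written as $\{z,a_z\}$ and $\{z,b_z\}$. They meet only in $z$, and $\{z,a_z\}$ meets $\{z',b_{z'}\}$ for all $z,z'$. Suppose that $|Z\cap B|\ge5$. For a fixed $z$, the at least three vertices $z'\notin\{z,a_z\}$ have $b_{z'}\in\{z,a_z\}$. So $b_x=b_y=c$ for some distinct $x,y\ne c$. Every inner terminal set avoiding $c$ equals $\{x,y\}$; in particular this is the terminal set of $E_x$. Take distinct $z,z'\in Z\cap B$ outside $\{x,y,c\}$. Then $a_z=c$ and $b_{z'}\in\{x,y\}$, so $\{z,a_z\}$ misses $\{z',b_{z'}\}$, a contradiction.
\end{proof}

\claim{4} Every triangle in $Z$ has a vertex adjacent to fewer than $\nu$ bands.
\begin{proof}
Suppose not, and let $B$ be the block containing the triangle. Say that two of its three vertices \emph{agree} on a band if they have the same unique position on it.

Suppose that $z$ and $z'$ agree on the band of $E_z$. Then $a_z\notin\{z,z'\}$, and $\{z',a_z\}$ is the terminal set of an inner ear. By Claim 3, $b_z=z'$. It follows that $z$ and $z'$ do not agree on the band of $Q_z$, and that the third vertex does not agree with them on the band of $E_z$. The same holds with $E_z$ and $Q_z$ exchanged.

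Now take an inner band and an outer band, each carrying one of the six ears of the three vertices. On neither band do all three vertices agree. Write $p_i$ and $q_i$ for positions of the $i$th vertex on these two bands. If $p_i<p_{i'}$ for some choice of positions, with $i\ne i'$, and $i''$ is the third index, then $q_i\le q_{i''}\le q_{i'}$ for every choice. Otherwise the triangle supplies crossing paths. The same holds with $p$ and $q$ exchanged.

We may assume that $p_1<p_3$ for some choice. Then $q_1\le q_2\le q_3$ always, and $q_1<q_3$ for some choice, so $p_1\le p_2\le p_3$ always. By symmetry assume that $p_1<p_2$ for some choice. Then $q_3\le q_2$ always, so vertices $2$ and $3$ agree on the outer band. Hence $q_1<q_2$ for some choice, and they agree on the inner band as well.

At most one pair agrees on each band. So a single pair agrees on the bands of all six ears. This contradicts the second paragraph.
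\end{proof}

\claim{5} The cost is at most $\nu|Z|+t+\frac53(|Z|-1)$.
\begin{proof}
A vertex of $Z\sm Q$ has at most one neighbour in each inner band, by (\ref{e:ears}). Let $Q$ be inserted into the outer band $L$. Fix an inner band $L'$, let $Z'$ be the set of vertices of $Z\cap Q$ adjacent to it, and let $V'$ be the set of their neighbours in $L'\cap(S\cup R)$.

Represent the parts of $L$ before and after $Q$ by two vertices, and join the first of them to the vertex of $R$ in $L'$. The edges from these two vertices and $Z'$ to $V'$ do not cross, so there are at most $|Z'|+|V'|+1$ of them. Hence $e(Z',V')$ exceeds the number of vertices of $V'\cap S$ newly adjacent to $L$ by at most $|Z'|+1$.

The cost is therefore at most $e(Z)+t+\sum_{z\in Z}\nu(z)$, where $\nu(z)$ is the number of bands adjacent to $z$. By Claim 3 every block of the graph induced on $Z$ has at most four vertices. By Claim 4 every $K_4$ block has at least two vertices with $\nu(z)<\nu$, so there are at least as many such vertices as $K_4$ blocks. Summing over the blocks gives $e(Z)-\sum_z(\nu-\nu(z))\le\frac53(|Z|-1)$, as required.
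\end{proof}

We have $\nu\le j-2$ and $\nu\le t+\ell\le j-t$. So the cost in Claim 5 is at most $(j-\frac16)|Z|$, except when $t\ge2$, $|Z|=1$ and the cost is exactly $j$. In this exceptional case call the removed vertex \emph{tight}.

When no further step is possible, delete the outer bands temporarily. Take a maximal chain of separations of order $t$ with $R$ on the left and $R'$ on the right. Consider a basic patch, with left ends $X$, right ends $X'$ and interior $I$.

\claim{6} If $I$ meets the final set $S$, then $I$ is a pocket.
\begin{proof}
By Menger's theorem and the maximality of the chain, each vertex of $I$ is avoided by some linkage of the patch. For the same reason, for distinct $z,z'\in I$ the patch has $t+1$ disjoint paths from $X+z$ to $X'+z'$.

Suppose that $u<v$ in an outer band have neighbours $z,z'\in I$, respectively. If $z=z'$, then $z$ is an outer ear avoided by a linkage. Otherwise (C3) shows that one of the $t+1$ paths joins $z$ to $z'$, and again we have such an ear. In both cases a further step is possible. Hence $I$ has at most one neighbour in each outer band. By (C1), $|N(I)|=2t+\ell$, and the claim follows.
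\end{proof}

Assign each vertex and edge counted in the final value of $\Phi$ to the first basic patch containing it. If $I\cap S=\emptyset$, the patch contributes at most $2t-1+\ell\le j-1$ for each vertex of $S\cap(X'\sm X)$. If $I$ is a pocket, then it is not heavy, so the patch contributes at most $j|S\cap(I\cup X')|-1$.

Return to the original set $S$. Let $c_0$ be the number of these pockets. Let $S_0$ consist of the vertices of $S$ which are not tight and do not survive to the end inside one of these pockets. We have shown that
\begin{equation}\label{e:deficit}
\Phi(S)\le j|S|-\delta_1(|S_0|+c_0),\qquad\text{where }\delta_1=\min\{\delta_0,\tfrac16,\tfrac1{t+1}\}.
\end{equation}

\claim{7} The number of tight vertices is $O_k(|S_0|)$.
\begin{proof}
Let $z$ be tight. Then $z$ was inserted into an outer band $L$. At that time it had two neighbours $z^-<z^+$ in each inner band, each of which was in $R$, or was in $S$ and already adjacent to $L$. As there are no crossing edges, $z^-$ has no neighbour after $z$ in $L$, and $z^+$ has none before $z$. In particular $z^+$ is in $S$ and has a neighbour after $z$.

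Let $x$ and $y$ be the vertices $z^+$ from two different inner bands. They are not both tight. Indeed, suppose that $x$ is removed first, in a tight step. It then has a neighbour $w\ne y$ in the inner band containing $y$. Both $x$ and $y$ are adjacent to $z$ and to a later vertex of $L$. So whatever the order of $w$ and $y$, a path from $w$ through $x$ to $L$ crosses an edge from $y$ to $L$, a contradiction. Also neither $x$ nor $y$ lies in a final pocket, as each has two neighbours in $L$. Hence we can choose $z^+\in S_0$. Similarly we can choose $z^-\in S_0\cup R$.

Two tight vertices inserted into the same band $L$ cannot give the same pair $(z^-,z^+)$, as the one inserted first would lie both before and after the other. Contracting each tight $z$ into $z^-$ shows that these pairs are edges of a minor on $S_0\cup R$. This minor has $O_k(|S_0|+t)$ edges~\cite{Mader}. Since $S_0\ne\emptyset$ whenever there is a tight vertex, the claim follows.
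\end{proof}

Theorem~\ref{thm:count} follows from (\ref{e:deficit}) and Claim 7.

\section{Proof of Theorem~\ref{thm:pocket}}\label{sec:pocket}

We first convert complete minors into rooted ones, adapting an argument of Robertson and Seymour~\cite{RS13}.

\begin{lem}\label{lem:root}
Let $X,X'$ be disjoint triples in a graph $G$, and call the vertices of $X_0=X\cup X'$ roots. Let $G^+$ be obtained from $G$ in one of the following ways:
\begin{itemize}
\item[(a)] delete one root and make the other five a clique;
\item[(b)] contract an edge of $G$ between two roots and make the five resulting roots a clique;
\item[(c)] make $X$ and $X'$ cliques.
\end{itemize}
Suppose that $G^+$ has a model of $K_{8+\eta}$, where $\eta\in\{0,1\}$, in which every branch set contains a root or a vertex with a $6$-fan to $X_0$ in $G$. Then $G$ has a model of $K_{3,3}^-$ (if $\eta=0$) or $K_{3,3}$ (if $\eta=1$) with sides rooted at $X$ and $X'$.
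\end{lem}
\begin{proof}
Consider partitions of $V(G)$ into $8+\eta$ nonempty parts, calling a part \emph{free} if it has no root, with the following properties.
\begin{itemize}
\item[(1)] Each free part is connected and adjacent to all other parts. Every component of every other part contains a root.
\item[(2)] Every $W\subseteq V(G)\sm X_0$ containing a free part has $|N(W)|\ge6$.
\item[(3)] At most five parts contain roots. If three parts contain two roots each, then one of them contains a path between its roots.
\end{itemize}
We first find such a partition. Discard the components of $G^+$ which do not contain the model, and extend the model to a partition of $G^+$ into connected sets. In case (b) this suffices. In case (c), if six parts contain roots then we already have a rooted $K_{3,3}$. Otherwise (3) holds, because among three pairs of roots one meets both $X$ and $X'$, and its part is connected in $G$. In case (a), if five parts contain roots, add the deleted root to one of them. Otherwise add it to a part containing one of its neighbours.

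We show by induction on $v(G)$ that (1)--(3) imply the conclusion. Suppose that a part contains an edge $f$ with an end outside $X_0$. Contracting $f$ preserves (1) and (3). If it destroys (2), then some $W$ containing a free part has $|N(W)|=6$, with both ends of $f$ in $N(W)$. By (2), six disjoint paths join $N(W)$ to $X_0$. Restrict the partition to $W\cup N(W)$, with $N(W)$ as the set of roots. Properties (1) and (2) persist, and $f$ guarantees (3). In either case induction applies.

We may therefore assume that the free parts are single vertices, forming a clique $F$, and that the other $s\le5$ parts partition $X_0$. By (2) and Hall's theorem, any set of at most $|F|=8+\eta-s$ roots can be matched into $F$. We contract such a matching. Matched roots become pairwise adjacent. At least $2s-6$ roots are \emph{single}, that is, form a part by themselves, and a single root is adjacent to all matched roots.

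If $|F|\ge6$ we are done. Otherwise, if $\eta=1$, leave unmatched $s-3$ single roots on the same side. Now let $\eta=0$. If $s=4$, leave two single roots unmatched. If $s=3$ and some root is single, leave it unmatched. If $s=5$, one of the two non-single roots has at least two neighbours in $F$. Match the side containing the other non-single root. In each case at most one required edge is missing.

It remains to treat three pairs, with $|F|=5$. By (3), one pair $\{x,y\}$ is an edge. Every vertex of $F$ is adjacent to $x$ or $y$, so we may assume that $x$ has three neighbours in $F$. Match the other five roots, with $y$ matched to $c$. It suffices to make the unmatched root adjacent to two roots of the opposite side, so assume that this fails for $x$. Then $x$ is adjacent to $c$, and we may match $x$ to $c$ in place of $y$.

If $x,y$ are on the same side, then $y$ is adjacent to the at least two vertices matched to the opposite side which $x$ misses, and we leave $y$ unmatched. Suppose that they are on opposite sides. Then each of $x,y$ is adjacent to the vertices matched to the other two roots of its own side. Some root $w$ of another pair is adjacent to $c$. Match $w$ to $c$, give its former vertex to whichever of $x,y$ is on its side, and leave the other of $x,y$ unmatched. That root is adjacent to $w$ and to its own partner.
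\end{proof}

We now prove Theorem~\ref{thm:pocket}. Delete the edges inside $X$ and inside $X'$, and suppose that the conclusion fails. We choose disjoint $X$--$X'$ paths $P_t,\dots,P_4$ one at a time. When $s$ paths remain to be routed, let $S_s$ and $Y_s$ be the parts of $S$ and $Y$ outside the chosen paths. For $z\in Y_s$ let $h(z)$ be the number of chosen paths on which $z$ has a neighbour in $S$. Put
$$\Psi_s=e(S_s)+\sum_{z\in Y_s}h(z)-(t+s+\eta)|Y_s|-\tfrac{3s}2|S_s\cap X'|.$$
Then $\Psi_t\ge\frac12|S\cap X'|$. Note that $\Psi_s>0$ implies $Y_s\ne\emptyset$.

\claim{1} For $s\ge4$ we can choose $P_s$ so that $s-1$ further disjoint paths remain, $\Psi_{s-1}\ge\Psi_s$, and $Y_{s-1}\ne\emptyset$.
\begin{proof}
Let $\mathcal P$ consist of $s$ disjoint $X$--$X'$ paths avoiding the chosen ones, with as few vertices as possible. We sum $\Psi_{s-1}-\Psi_s$ over the $s$ choices of $P_s\in\mathcal P$.

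By minimality, a maximal chain of separations of order $s$ between the two sets of ends, in the graph induced on $\mathcal P$, has basic patches with empty interiors. Each of these patches contains one or two vertices of each path. Charge each edge within $S_s$ to its end which appears later in the chain, splitting the charge equally in a tie. A vertex is charged at most $1$ from its own path and at most $\frac32$ from each other path, and the vertices of $X$ are not charged. An edge between two paths is lost for two choices of $P_s$.

A vertex of $Y_s$ on $\mathcal P$ with neighbours in $S$ on $a\le s-1$ other paths therefore contributes at least
$$2s+(s-1)+a-(1+3a)\ge s.$$
A vertex of $S_s\cap X'$ contributes at least $\frac32(2s-1)-(3s-2)>0$.

Now let $z\in Y_s$ be off $\mathcal P$. By minimality its neighbours on each path lie among three consecutive vertices. Suppose that $z$ has at least two neighbours in $S$ on $a$ paths, and three on $\tau\le a$ of them. It contributes $s-a-\tau$. If this is negative, divide the deficit equally among the middle vertices of its $\tau$ triples. These belong to $Y_s$, and each receives at most $(2a-s)/a$. Here $s/2<a\le s$, and
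\begin{equation}\label{e:amgm}
\frac{2a-s}{a}\le\frac s2\cdot\frac{(a-1)(a-2)}{(s-1)(s-2)}.
\end{equation}
For $a\ge4$ this follows from $(2a-s)(s-2)\le(a-1)^2$. For $a=3$ we have $s\in\{4,5\}$, and it is checked directly.

Fix a vertex $v$ of a path $P\in\mathcal P$, and two other paths $Q,Q'\in\mathcal P$. We claim that at most two vertices off $\mathcal P$ have a triple centred at $v$ and at least two neighbours on each of $Q$ and $Q'$. Suppose that there are three. Their neighbours on $Q$ all lie among consecutive vertices $q_1,q_2,q_3$, where $q_1$ is the first such neighbour. Otherwise, exchanging the tails of $P$ and $Q$ through two of them would save a vertex. Define $q_1',q_2',q_3'$ on $Q'$ similarly.

Suppose that $q_1$ and $q_1'$ are adjacent to different ones of the three vertices. Cut $Q$, $Q'$ and $P$ just after $q_1$, $q_1'$ and $v$. Each of the three vertices is adjacent to all three right parts, and they can be added to distinct left parts. Otherwise two of the vertices are adjacent to all of $q_2,q_3,q_2',q_3'$. Then cut just before $q_3$, $q_3'$ and $v$, and argue with left and right exchanged. In both cases we get a rooted $K_{3,3}$, a contradiction.

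So the values $\binom{a-1}2$ of the vertices charging $v$ add up to at most $2\binom{s-1}2$. By (\ref{e:amgm}), $v$ receives at most $s$. The total is thus nonnegative, and it is positive if $Y_s$ lies on $\mathcal P$. A best choice of $P_s$ is as required.
\end{proof}

Complete $P_4,\dots,P_t$ to $t$ disjoint $X$--$X'$ paths by adding $P_1,P_2,P_3$. Let $\lambda=t+3+\eta$, and choose a minimal nonempty $Z\subseteq Y_3$ maximizing
$$\sigma=e(Z)+e(Z,S_3\sm Y_3)+\sum_{z\in Z}h(z)-\lambda|Z|.$$
Regard each $P_i$ with $i\ge4$ as one vertex, so that $\sigma+\lambda|Z|$ counts edges. By Claim 1, $\sigma\ge0$, and $\sigma>0$ unless $S\cap X'=\emptyset$. Every nonempty $Z'\subseteq Z$ is incident with more than $\lambda|Z'|$ counted edges, except that equality holds when $Z'=Z$ and $\sigma=0$.

We use Theorem~\ref{thm:89} in the following form. Suppose that a graph consists of a clique of size $r$ and $m\ge1$ other vertices, which are incident with $\rho$ edges. Then
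\begin{equation}\label{e:89}
\text{it has a $K_{8+\eta}$ minor if $r\le5$ and $\rho>(6+\eta)m$, or if $r\le4$ and $\rho\ge(6+\eta)m$.}
\end{equation}

Call a set $W$ disjoint from $X\cup X'$ \emph{narrow} if it meets $Z$, meets at most three of the paths $P_i$, and has $|N(W)|\le t+2$. Initially no set is narrow, since $2t\ge t+3$. Contract edges of $P_4,\dots,P_t$ one at a time for as long as this remains true.

Suppose first that all these paths become single vertices. Then each vertex of $Z$ has a fan to all $t+3$ ends. Delete the $t-3$ contracted paths, which loses at most $(t-3)|Z|$ counted edges. If $|S_3\cap X'|=3$, then $\Psi_3\ge0$ shows that $Z$ and the six remaining ends span at least $(6+\eta)|Z|+14$ edges. After the six edges of Lemma~\ref{lem:root}(c) are added, Theorem~\ref{thm:89} applies. If $|S_3\cap X'|<3$, use (\ref{e:89}) and Lemma~\ref{lem:root}(a). In both cases the conclusion of the theorem holds.

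Otherwise some edge $uu'$ cannot be contracted. Then there is a set $W$, disjoint from $X\cup X'$, which meets $Z$ and at most three paths, such that $|N(W)|=t+3$ and $u,u'\in N(W)$. Each vertex of $Z\cap W$ has a $(t+3)$-fan to $N(W)$.

\claim{2} There are six disjoint paths from $N(W)$, three to $X$ and three to $X'$, which together with $t-3$ of the paths $P_i$ are pairwise disjoint and avoid $W$.
\begin{proof}
Identify $W$ to a vertex $w$. If $i$ of the paths meet $W$, they contain a $2i$-fan from $w$ to their ends, avoiding the other paths. Suppose that $i<3$. As no set is narrow, there is a $(t+3)$-fan from $w$ to the union of these $2i$ ends and the other $t-i$ paths. We may assume that it uses all $2i$ ends. Since $t+3-2i>t-i$, two of its paths end on the same $P_a$. Extend them to the two ends of $P_a$. This increases $i$ by one, and we repeat until $i=3$.
\end{proof}

Let $X_0\subseteq N(W)$ consist of the first vertices of these six paths. We finish by applying Lemma~\ref{lem:root} on $W\cup X_0$. Form \emph{groups} as follows. Each nonempty set $V(P_i)\cap(W\cup N(W))$ with $i\ge4$ is a group, and every other vertex of $N(W)$ is a group by itself. Each component of a group meets $N(W)$. Discard the at most $t-3$ groups meeting $N(W)\sm X_0$.

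If the group of $u$ and $u'$ is kept, we use case (b) of Lemma~\ref{lem:root}. Otherwise we use case (a), deleting a vertex of $X_0$ which is in no kept group. If there is no such vertex, then $u,u'\notin X_0$. So at most $t-4$ groups have been discarded, and we discard one more.

Now at most five groups are kept, and in $G^+$ they can be contracted to a clique. At least $(6+\eta)|Z\cap W|$ counted edges incident with $Z\cap W$ remain. If equality holds, then $Z\subseteq W$, $S\cap X'=\emptyset$, and $t-3$ groups receiving counted edges were discarded. In that case at most $t$ groups receive counted edges, and at most three of these are kept. So (\ref{e:89}) applies in all cases. Lemma~\ref{lem:root} and Claim 2 complete the proof of Theorem~\ref{thm:pocket}.

\section{Concluding remarks}

\subsubsection*{The size threshold in Theorem~\ref{thm:main}.}

Our proof uses Ramsey's theorem and the grid theorem repeatedly, so the value of $N$ it gives is enormous. The random graphs of~\cite{Kos,Tho} show that $N$ must grow at least like $p\sqrt{\log p}$. It would be interesting to know whether $N$ can be polynomial in $p$.

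\subsubsection*{Lower connectivity.}

By J{\o}rgensen's description of the extremal graphs for $K_8$~\cite{Jor}, gluing copies of $K_{2,2,2,2,2}$ along cliques of size five gives arbitrarily large $5$-connected graphs with no $K_8$ minor and one edge more than Mader's bound. Adding universal vertices shows that the connectivity in Theorem~\ref{thm:main} cannot be lowered for any $p\ge8$. These examples still have asymptotic density $p-2$. We do not know the least connectivity for which large graphs with no $K_p$ minor have at most $p-2+o(1)$ edges per vertex.

\end{document}
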